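\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\afrak}{\mathfrak{a}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Prob}{\operatorname{Prob}}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\title{\large The Auslander conjecture for extensions of a solvable holonomy\\ by a semisimple one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A conjecture going back to \cite{aus} predicts that affine crystallographic groups are virtually polycyclic. We prove it, in every dimension, when the linear part preserves a subspace on which its Zariski closure is semisimple and modulo which it is virtually solvable. The extension need not split, so the linear part is in general not reductive. In contrast with the results of Tomanov and Soifer, there is no condition on the real rank.
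\end{abstract}

\section{Introduction}

Let $V$ be a real vector space of finite dimension and let $\Gamma$ be a group of affine transformations of $V$. The group is {\em crystallographic} if it acts properly discontinuously with compact quotient. The torsion free crystallographic groups are the fundamental groups of compact complete affine manifolds. The {\em Auslander conjecture} \cite{aus} states that every crystallographic group is virtually polycyclic.

It was proved in dimension $3$ by Fried and Goldman \cite{fg}, and in dimension at most $5$ by Tomanov \cite{tom2}. For dimension $6$ see Abels, Margulis and Soifer \cite{ams6}. It also holds when the linear part preserves a quadratic form of index one \cite{gk} or two \cite{ams05}, or lies in a reductive group of real rank one \cite{gm}.

\paragraph{Proper affine actions.} Properness alone does not give the conclusion. Margulis \cite{mar} found free groups acting properly on $\R^3$, and in \cite{ams02} such actions are constructed with linear part Zariski dense in $\SO(2k+2,2k+1)$. Hence for these linear parts one has to use the compactness of the quotient. The cases of $\SO(4,3)$ and of the split group $G_2$ are singled out in \cite{ams6}. A second difficulty is that the conjecture does not reduce in any evident way to reductive linear parts. A subspace $W$ preserved by the linear part defines a foliation of $\Gamma\backslash V$, but its leaves need not be compact, and the action on $V/W$ need not be proper. So neither $W$ nor $V/W$ need carry a crystallographic group.

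\paragraph{The result.} We deal with both difficulties when the semisimple part of the holonomy acts along such a foliation.

\begin{thm*}[Theorem \ref{main}] Let $\Gamma$ be a crystallographic group of $V$ whose linear part preserves a subspace $W$. Suppose that the linear part has semisimple Zariski closure on $W$ and is virtually solvable on $V/W$. Then $\Gamma$ is virtually polycyclic.
\end{thm*}

\noindent The closest published results are those of Tomanov \cite{tom1,tom2} and Soifer \cite{soi}. They allow an arbitrary radical, but require the simple factors of the Zariski closure to have real rank at most one. We do not prove the full conjecture: the semisimple factors must act trivially on $V/W$, and the radical must act trivially on $W$.

The proof counts the translates of a ball that meet one leaf. Properness bounds the growth of the linear part by the rate at which these translates become thin. Since the translates also cover the leaf, we can build a random product that exceeds this bound.

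\section{The fibered action}

\subsection{The reduction}

Let $\Gamma$ and $W$ be as in the theorem and let $T=V/W$. We identify $V$ with $T\times W$, so that
\begin{align}
\gamma(t,y)=\bigl(\gamma t,\ \ell(\gamma)y+\tau(\gamma,t)\bigr),
\end{align}
where $\ell(\gamma)$ is linear and $\tau(\gamma,t)$ is affine in $t$. Let $L$ be the group of real points of the Zariski closure of $\ell(\Gamma)$. After passing to a subgroup of finite index, $\Gamma$ is torsion free, it acts on $T$ through a solvable group, and $L$ is Zariski connected. In particular $L\subset\SL(W)$. We may replace $W$ by the invariant complement of the $L$-fixed vectors, so we assume that $L$ fixes no nonzero vector.

Let $\Gamma_1$ be the kernel of the action on $T$ and set
\begin{align}
\Lambda=\ell(\Gamma),\qquad \Lambda_1=\ell(\Gamma_1),\qquad \Gamma_0=\Gamma_1\cap\ker\ell .
\end{align}
The group $\Gamma_1$ contains a term of the derived series of $\Gamma$. Hence $\Lambda_1$ is Zariski dense in $L$.

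\begin{lem}\label{transl} If $\Gamma_0$ is nontrivial, then it is free abelian of finite rank, and there is a nonzero $L$-invariant subspace $W'\subset W$ such that $\Gamma/\Gamma_0$ acts properly and cocompactly on $V/W'$.
\end{lem}
\begin{proof} The group $\Gamma_0$ acts freely and properly by translations on the fiber over $t$. So it is a lattice in the span $W'(t)$ of the vectors $\tau(\delta,t)$ with $\delta\in\Gamma_0$. As $\Gamma_0$ is normal we have $W'(\gamma t)=\ell(\gamma)W'(t)$. Taking $\gamma$ in $\Gamma_1$ shows that $W'(t)$ is $L$-invariant, and then $W'(\gamma t)=W'(t)$ for all $\gamma$.

For fixed $t_0$, the points $(t,y)$ with $W'(t)\subset W'(t_0)$ therefore form a $\Gamma$-invariant affine subspace. It is all of $V$, because $\Gamma$ has cohomological dimension $\dim V$. Thus $W'=W'(t)$ is independent of $t$. Finally $\Gamma_0$ acts cocompactly on the preimage of each compact subset of $V/W'$, which gives the properness.
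\end{proof}

\begin{lem}\label{discr} The group $\Lambda$ is discrete. If $\Gamma_0$ is trivial, then $\ker\ell$ acts properly on $T$.
\end{lem}
\begin{proof} We use Auslander's theorem \cite[Theorem 8.24]{rag}: if a discrete subgroup of a Lie group is projected modulo a closed connected solvable normal subgroup, then the closure of its image has solvable identity component. The kernel of $\ell$ on the Zariski closure of $\Gamma$ is solvable and has finitely many components. Hence the Lie algebra of the closure of $\Lambda$ is solvable. By Zariski density it is an ideal in the Lie algebra of $L$, so it is zero.

If $\Gamma_0$ is trivial, then every $\delta\in\ker\ell$ commutes with every $f\in\Gamma_1$. This reads
\begin{align}
(\ell(f)-1)\,\tau(\delta,t)=\tau(f,t)-\tau(f,\delta t).
\end{align}
There are finitely many $f$ such that the maps $\ell(f)$ have no common nonzero fixed vector. So $\tau(\delta,t)$ is bounded when $t$ and $\delta t$ lie in a compact set. By properness on $V$ there are finitely many such $\delta$.
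\end{proof}

From now on, until Theorem \ref{main}, we assume that $\Gamma_0$ is trivial and that $d=\dim W$ is positive. Our aim is a contradiction. Note that $\ell$ identifies $\Gamma_1$ with $\Lambda_1$. Moreover $L$ is not compact, since otherwise $\Lambda$ would be finite and $L$ trivial.

\subsection{The Cartan projection}

Choose a Euclidean structure on $W$ for which $L$ is stable under transposition, and let $K$ be the group of isometries in $L$. Let $\afrak$ be a Cartan subspace, $\afrak^+$ a closed Weyl chamber, $A=\exp\afrak$, and $M$ the centralizer of $A$ in $K$. Let $N^+$ and $N^-$ be the unipotent subgroups given by the positive and negative roots. The {\em big cell} $N^-MAN^+$ is Zariski open in $L$.

A Zariski dense subgroup contains a loxodromic element \cite{bl}. After conjugating our choices, we may thus assume that $\Lambda_1$ contains an element $g_0\in M\exp(a_0)$ with $a_0$ in the interior of $\afrak^+$.

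The Cartan projection $\mu\colon L\to\afrak^+$ is defined by $l\in K\exp(\mu(l))K$. It changes by a bounded amount when $l$ is multiplied by bounded elements, and $\mu(l^{-1})=\iota\mu(l)$ for the opposition involution $\iota$. We write $\mu(\gamma)$ for $\mu(\ell(\gamma))$. A nonempty set $P$ has {\em level} $\nu\in\afrak$ if $|\mu(p)-\nu|\le1$ for all $p\in P$.

Fix an orthonormal basis of $W$ that diagonalizes $\afrak$, with weights $\chi_1,\dots,\chi_d$. With the notation $x^-=\max(-x,0)$ we define
\begin{align}
\varphi(\nu)=\sum_{j=1}^d\chi_j(\nu)^- .
\end{align}
The weights span $\afrak^\ast$ and their sum is zero. Hence $\varphi$ is a norm on $\afrak$ and $\varphi\circ\iota=\varphi$.

The letter $C$ and the symbol $O(\cdot)$ stand for constants that depend only on $\Gamma$, on the choices made in this section, and later on the vector $\theta$ of Subsection \ref{crit}. Their value may change from line to line.

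\subsection{The tiles}

Let $B_\rho$ be the closed ball of radius $\rho$ about $0$ in $W$. After rescaling the metric, there is a compact set $T_0\subset T$ such that the translates of $T_0\times B_1$ cover $V$. For $t\in T_0$ let
\begin{align}
\Gamma(t)=\{\gamma\in\Gamma \mid \gamma^{-1}t\in T_0\}.
\end{align}
It is a union of cosets of $\Gamma_1$. For $\gamma\in\Gamma(t)$ we define a volume preserving affine map $\gamma_t$ of $W$ by $\gamma(\gamma^{-1}t,y)=(t,\gamma_ty)$. These maps satisfy $(\gamma\gamma')_t=\gamma_t\circ\gamma'_{\gamma^{-1}t}$. The following properties hold uniformly in $t\in T_0$.
\begin{itemize}
\item[(T1)] The {\em tiles} $\gamma_tB_1$, for $\gamma\in\Gamma(t)$, cover $W$.
\item[(T2)] For each $\rho$ there is a number $m(\rho)$ such that each point lies in $\gamma_tB_\rho$ for at most $m(\rho)$ elements $\gamma\in\Gamma(t)$.
\item[(T3)] At most $C$ elements of $\Gamma(t)$ have the same image under $\ell$.
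\end{itemize}
They follow from cocompactness, properness and Lemma \ref{discr}, respectively.

\subsection{Letters}

This subsection is a version of the techniques of \cite{ams95,ben,quint}, in the form that we need. Fix compact neighborhoods $U_1,U_2$ of the identity in $N^-$, with $U_1$ in the interior of $U_2$. Fix a compact neighborhood $U^+$ of the identity in $N^+$ such that $U^+U_2$ lies in the big cell. The elements of $U^+U_2$ can be written $u'z'v'$, with factors in compact subsets of $N^-$, $MA$ and $N^+$.

We call $z\in M\exp(a)$ {\em $r$-regular} if $\alpha(a)\ge r$ for all simple roots $\alpha$. Choose $r_0$ so large that, for all such $u',z'$ and every $r_0$-regular $z$,
\begin{align}\label{r0}
U_1\,zu'z^{-1}\subset U_2\quad\text{and}\quad zz'\ \text{is $1$-regular}.
\end{align}
A {\em letter} is an element of $\Lambda$ that lies in $U_1zU^+$ for some $r_0$-regular $z$. An element of $\Gamma$ is a letter if its image under $\ell$ is one.

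\begin{lem}\label{hat} There is a finite set $F\subset\Gamma_1$ such that for each $\gamma\in\Gamma$ some product $\hat\gamma=f\gamma f'$ with $f,f'\in F$ is a letter.
\end{lem}
\begin{proof} By Zariski density, every compact subset of $L$ can be moved into a compact subset of the big cell by multiplying each of its elements by one of finitely many elements of $\Lambda_1$. This can be done on either side.

Write $\ell(\gamma)=kak'$ with $a=\exp\mu(\gamma)$. First choose $f_2$ so that $k'f_2=u_2z_2v_2$ has bounded factors. The element $au_2a^{-1}$ is bounded, so we can then choose $f_1$ such that $f_1k\,au_2a^{-1}=u_1z_1v_1$ has bounded factors. We get
\begin{align}
f_1\ell(\gamma)f_2=u_1\cdot z_1az_2\cdot (az_2)^{-1}v_1(az_2)v_2,
\end{align}
where the factors in $N^-$ and $N^+$ are bounded. Multiplying on both sides by a fixed large power of $g_0$ gives a letter.
\end{proof}

We use the same notation $\hat l$ for $l\in\Lambda$. The map $\gamma\mapsto\hat\gamma$ is at most $|F|^2$-to-one. We fix $c_0$ such that $|\mu(\hat\gamma)-\mu(\gamma)|\le c_0-1$ for all $\gamma$.

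\begin{lem}\label{flat} There is a compact set $\Omega\subset L$ with the following property. Let $g=b_1\cdots b_N$ be a product of letters of $\Lambda$, with partial products $\pi_i=b_1\cdots b_i$. Then $g$ lies in the big cell, its component $h$ in $N^-$ lies in $U_2$, and for all $i$ we have
\begin{align}\label{flateq}
\pi_i\in h\exp(\mu(\pi_i))\,\Omega,\qquad \mu(\pi_i)=\mu(\pi_{i-1})+\mu(b_i)+O(1).
\end{align}
\end{lem}
\begin{proof} Set $u_N=1$. By \eqref{r0} and descending induction we can write $b_iu_i=u_{i-1}z_iv_i$. Here $u_{i-1}\in U_2$, the element $v_i\in N^+$ is bounded, and $z_i\in M\exp(a_i)$ is $1$-regular with $a_i=\mu(b_i)+O(1)$. Hence
\begin{align}
\pi_iu_i=u_0\,z_1\cdots z_i\prod_{s=1}^i(z_{s+1}\cdots z_i)^{-1}v_s(z_{s+1}\cdots z_i).
\end{align}
The factor of index $s$ is within $O(e^{s-i})$ of the identity, so the last product is bounded. It follows that $\mu(\pi_i)=a_1+\dots+a_i+O(1)$, and that \eqref{flateq} holds with $h=u_0$. The case $i=N$ identifies $u_0$ as the component of $g$ in $N^-$.
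\end{proof}

The element $h$ depends on $g$ and not on its factorization. This allows us to recover letters from their Cartan projections.

\begin{lem}\label{decode} Let $g,\pi\in\Lambda$ and $\nu_1,\dots,\nu_k\in\afrak$. There are at most $C^k$ sequences of letters $b_1,\dots,b_k$ with $|\mu(b_i)-\nu_i|\le c_0$ such that $\pi,\pi b_1,\dots,\pi b_1\cdots b_k$ are consecutive partial products in a factorization of $g$ into letters.
\end{lem}
\begin{proof} By \eqref{flateq} we have $\pi b_1\in h\exp(\mu(\pi)+\nu_1)\Omega'$ for a fixed compact set $\Omega'$. A left translate of $\Omega'$ contains at most $C$ elements of the discrete group $\Lambda$. We conclude by induction on $k$.
\end{proof}

Now let $g\in\Gamma$ be a product of letters and let $\pi\in\Gamma(t)$ be a partial product. Let $h$ be attached to $\ell(g)$ as above. We define the {\em widths} and the {\em center} of $\pi$ by
\begin{align}
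w_j(\pi)=e^{\chi_j(\mu(\pi))},\qquad (c_1(\pi),\dots,c_d(\pi))=h^{-1}\pi_t(0).
\end{align}
By \eqref{flateq} the tile of $\pi$ is comparable to a box:
\begin{align}\label{box}
h^{-1}\pi_tB_{\rho/C}\ \subset\ \prod_{j=1}^d\bigl[c_j(\pi)-\rho w_j(\pi),\,c_j(\pi)+\rho w_j(\pi)\bigr]\ \subset\ h^{-1}\pi_tB_{C\rho}.
\end{align}

\section{The growth of the linear part}

\subsection{The subgroup $\Gamma_1$}

The following bound plays the role of Ruelle's inequality between entropy and Lyapunov exponents.

\begin{prop}\label{ruelle} If $P\subset\Gamma_1$ has level $\nu$, then $\log|P|\le\varphi(\nu)+C$.
\end{prop}
\begin{proof} Fix $t\in T_0$, and let $\rho\ge1$ bound $|\hat p_t(0)|$ for $p\in P$. By Lemma \ref{decode} there are at least $(|P|/C)^N$ distinct products $g=\hat p_1\cdots\hat p_N$. Along such a product, $\log w_j$ increases at each letter by $\chi_j(\nu)$, up to an error of at most a constant $C_1$. Moreover
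\begin{align}
|c_j(\pi_i)-c_j(\pi_{i-1})|\le C\rho\,w_j(\pi_{i-1}).
\end{align}
If $\chi_j(\nu)\ge C_1+1$, then $w_j(g)\ge1$ and $|c_j(g)|\le C\rho\,w_j(g)$. In this case we set $I_j=[0,1]$. Otherwise $|c_j(g)|\le\rho e^{CN}$, and we let $I_j$ be the interval of length $\min(1,w_j(g))$ centered at $c_j(g)$.

The set $h(I_1\times\dots\times I_d)$ has volume at least $e^{-N(\varphi(\nu)+C)}$. It lies in the ball of radius $\rho e^{CN}$, and by \eqref{box} it lies in $g_tB_{C\rho}$. Hence (T2) gives
\begin{align}
(|P|/C)^N\,e^{-N(\varphi(\nu)+C)}\le m(C\rho)\,\rho^d e^{CN}.
\end{align}
We take $N$-th roots and let $N$ tend to infinity.
\end{proof}

\subsection{The group $\Lambda$}

An element of $\Gamma$ need not preserve any fiber, so the previous proof does not apply to $\Lambda$. We use instead that $\Lambda/\Lambda_1$ is amenable. That an amenable quotient does not affect symmetric growth rates is a known principle; see Roblin \cite{rob}, and Glorieux and Tapie \cite{gt} in higher rank.

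\begin{prop}\label{kesten} Let $P\subset\Lambda$ have level $\nu$. There are an integer $N\ge1$ and a set of letters $P'\subset\Lambda_1$ of some level $\nu'$ such that
\begin{align}
\nu'=N(\nu+\iota\nu)+O(N),\qquad |P'|\ge(|P|/C)^{2N}.
\end{align}
In particular
\begin{align}\label{growth}
2\log|P|\le\varphi(\nu+\iota\nu)+C\le2\varphi(\nu)+C.
\end{align}
\end{prop}
\begin{proof} Choose $p_1,\dots,p_N\in P$ and $q_1,\dots,q_N\in P^{-1}$ uniformly and independently, and let $g=\hat p_1\hat q_1\cdots\hat p_N\hat q_N$. Modulo $\Lambda_1$ the hats disappear, and $g$ is the $N$-th step of a symmetric random walk. By Kesten's theorem \cite{kes}, a symmetric random walk on an amenable group returns to the identity at even times $N$ with probability $e^{-o(N)}$. So for some $N$ we have $g\in\Lambda_1$ with probability at least $e^{-N}$.

By Lemma \ref{decode} each value of $g$ has probability at most $(C/|P|)^{2N}$. We thus get $(|P|/C)^{2N}$ elements of $\Lambda_1$, with Cartan projections $N(\nu+\iota\nu)+O(N)$. We replace them by letters using Lemma \ref{hat}. The projections are covered by $O(N^{\dim\afrak})$ unit balls, and we keep the most populated one. This gives $P'$. Inequality \eqref{growth} is Proposition \ref{ruelle} for $P'$, divided by $N$.
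\end{proof}

\subsection{The critical weights}\label{crit}

The {\em growth indicator} of $\Lambda$ is the function
\begin{align}
\psi(\nu)=\sup\ \limsup_{i\to\infty}\frac{\log|P_i|}{r_i}\ \in\ \R\cup\{-\infty\}.
\end{align}
The supremum is over the sequences $r_i\to\infty$ and the sets $P_i\subset\Lambda$ of level $\nu_i$ with $\nu_i/r_i\to\nu$. It is positively homogeneous. Quint \cite{quint} proved that it is concave for every discrete Zariski dense subgroup. By \eqref{growth} we have $\psi\le\varphi$.

For $\theta\in\R^d$ let $\vartheta_\theta=-\sum_j\theta_j\chi_j$. The linear forms that are bounded above by $\varphi$ are the $\vartheta_\theta$ with $\theta\in[0,1]^d$. By the Hahn-Banach theorem the convex set
\begin{align}
\Theta=\{\theta\in[0,1]^d\mid\psi\le\vartheta_\theta\}
\end{align}
is not empty. We fix $\theta\in\Theta$ for which the set
\begin{align}
J=\{j\mid\theta_j=1\}
\end{align}
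is minimal, and we write $\vartheta=\vartheta_\theta$. By convexity, every element of $\Theta$ has its coordinates in $J$ equal to $1$. From $\psi\le\vartheta$ and the compactness of the unit sphere of $\afrak$ we get
\begin{align}\label{count}
\#\{l\in\Lambda \mid |\mu(l)-\nu|\le1\}\le e^{\vartheta(\nu)+o(|\nu|)}\qquad\text{as }|\nu|\to\infty .
\end{align}

\begin{lem}\label{nonempty} The set $J$ is not empty.
\end{lem}
\begin{proof} Otherwise $\vartheta\le\kappa\varphi$ for some $\kappa<1$, and by \eqref{count} the sum of $e^{-\varphi(\mu(l))}$ over $\Lambda$ converges. The tile $\gamma_tB_1$ is an ellipsoid with semi-axes $e^{\chi_j(\mu(\gamma))}$, one of which is at most $1$. Hence for $R\ge1$ we have
\begin{align}
\vol(\gamma_tB_1\cap B_R)\le CR^{d-1}e^{-\varphi(\mu(\gamma))}.
\end{align}
By (T1) and (T3) this gives $\vol(B_R)\le CR^{d-1}$, which fails for large $R$.
\end{proof}

The next proposition says that $\Gamma_1$ can contract the coordinates in $J$ with almost no loss in the bound of Proposition \ref{ruelle}.

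\begin{prop}\label{cheap} There are arbitrarily large numbers $\lambda$ for which there is a set of letters $P\subset\Gamma_1$, of some level $\nu$, with
\begin{align}\label{cheapeq}
\chi_j(\nu)\le-\lambda\quad\text{for all } j\in J,\qquad \log|P|\ge\varphi(\nu)-\lambda/8 .
\end{align}
\end{prop}
\begin{proof} Let $\eta=1/40$. Suppose that $\psi\le\varphi+\eta\max_{j\in J}\chi_j$. By the Hahn-Banach theorem we would have $\psi\le\vartheta_{\theta'-\eta\xi}$ for some $\theta'\in[0,1]^d$ and some probability vector $\xi$ supported on $J$. Then $\frac12(\theta+\theta'-\eta\xi)$ would be an element of $\Theta$ with a coordinate in $J$ smaller than $1$, which is impossible.

So this inequality fails at some point. There $\max_{j\in J}\chi_j$ is negative, because $\psi\le\varphi$. By the definition of $\psi$ we find sets $P_1\subset\Lambda$ of level $\nu_1$ such that $\lambda_1=\min_{j\in J}(-\chi_j(\nu_1))$ is arbitrarily large and
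\begin{align}
\log|P_1|\ge\varphi(\nu_1)-\eta\lambda_1 .
\end{align}
By \eqref{growth} we have $\varphi(\nu_1+\iota\nu_1)\ge\varphi(\nu_1)+\varphi(\iota\nu_1)-2\eta\lambda_1-C$. Each term of $\varphi$ is subadditive, hence
\begin{align}
\chi_j(\nu_1+\iota\nu_1)^-\ge(1-2\eta)\lambda_1-C\qquad\text{for } j\in J.
\end{align}
Let $P$, of level $\nu$, be the set that Proposition \ref{kesten} attaches to $P_1$, and let $\lambda=N\lambda_1/2$. For large $\lambda_1$ we get $\chi_j(\nu)\le-\lambda$ on $J$, and
$\varphi(\nu)-\log|P|\le N(2\eta\lambda_1+C)\le5\eta\lambda$.
\end{proof}

\section{Computation of the probability of a product}

\subsection{The random product}

Fix $P,\nu,\lambda$ as in Proposition \ref{cheap}, with $\lambda$ large compared to the constants $C$ below. These constants do not depend on $P$. We write $C_P$ for constants that may also depend on $P,\nu,\lambda$. Then we fix a radius $R$ that is large compared to the constants $C_P$.

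Given $t\in T_0$ we define a random {\em step} as follows. Choose $x$ uniformly in $B_R$. Let $\gamma$ be the first element of $\Gamma(t)$, in a fixed enumeration of $\Gamma$, whose tile contains $x$. Let $b=\hat\gamma$ and
\begin{align}
H(b)=\max\Bigl(\log R,\ \max_{j\in J}\chi_j(\mu(b))\Bigr),\qquad k(b)=\lceil 2H(b)/\lambda\rceil .
\end{align}
Choose $p_1,\dots,p_{k(b)}$ uniformly and independently in $P$. The step is the word
\begin{align}
s=p_1\cdots p_{k(b)}\,b .
\end{align}
Since $P$ and $F$ act trivially on $T$, the point $s^{-1}t=\gamma^{-1}t$ is again in $T_0$. The next step is drawn at this point. Starting at a fixed $t_0\in T_0$ we obtain a random product $s_1\cdots s_N$ in $\Gamma(t_0)$.

Let $\omega_t(b)$ be the probability of drawing the letter $b$ at $t$. If $b=f\gamma f'$, then $f_t$ maps $\gamma_tB_1\cap B_R$ into $b_tB_C\cap B_{CR}$. Hence
\begin{align}\label{law}
\omega_t(b)\le CR^{-d}\vol(b_tB_C\cap B_{CR}).
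\end{align}
Only finitely many $\gamma$ can be drawn as $t$ varies, because $\gamma(T_0\times B_1)$ meets $T_0\times B_R$. So $|\mu(s_1\cdots s_N)|/N$ is bounded for fixed $R$.

We now fix $N$ and a value $g$ of the product that has positive probability. A sequence of at most $N$ steps is {\em admissible} if it can be completed to a sequence of $N$ steps of positive probability with product $g$. Widths and centers are taken with respect to $g$ and $t_0$, and we set $a_j=c_j(g)$.

\begin{lem}\label{anchor} If $\pi$ is the product of an admissible sequence, then $|c_j(\pi)-a_j|\le C_P\,w_j(\pi)$ for all $j\in J$.
\end{lem}
\begin{proof} Let $p_1\cdots p_kb$ be the next step in a completion. Set $\pi'=\pi p_1\cdots p_k$ and $H=H(b)$. Each $p_i$ multiplies the width $w_j$ by at most $e^{-\lambda+C}\le e^{-3\lambda/4}$. Therefore
\begin{align}
|c_j(\pi')-c_j(\pi)|\le C_P\,w_j(\pi),\qquad w_j(\pi')\le e^{-3H/2}w_j(\pi).
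\end{align}
We have $w_j(\pi'b)\le Ce^Hw_j(\pi')$, which is at most $w_j(\pi)/2$ since $e^H\ge R$. By \eqref{law} the sets $b_tB_C$ and $B_{CR}$ meet, where $t=\pi^{-1}t_0$. So \eqref{box} gives
\begin{align}
|c_j(\pi'b)-c_j(\pi')|\le C\bigl(Rw_j(\pi')+w_j(\pi'b)\bigr)\le C\,w_j(\pi).
\end{align}
Thus each step moves $c_j$ by at most $C_Pw_j$ and at least halves $w_j$. We sum over the remaining steps.
\end{proof}

\subsection{The estimate for one step}

For a partial product $\pi$ we define
\begin{align}
D_j(\pi)=w_j(\pi)+|c_j(\pi)-a_j|,\qquad \Psi(\pi)=\prod_{j=1}^dD_j(\pi)^{-\theta_j}.
\end{align}
We will use $\Psi$ in the manner of a Margulis function; compare \cite{emm}.

\begin{prop}\label{step} Let $\pi$ be the product of an admissible sequence of fewer than $N$ steps. Then
\begin{align}
\sum_s\Prob(s)\,\Psi(\pi s)\le C_P\,R^{-1/2}\,\Psi(\pi),
\end{align}
where $s$ runs over the steps that extend it to an admissible sequence, and $\Prob(s)$ is the probability of drawing $s$ at $t=\pi^{-1}t_0$.
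\end{prop}
\begin{proof} First fix $k$ and the letters $p_1,\dots,p_k$, and let $\pi'=\pi p_1\cdots p_k$. Let $S$ be the set of letters $b$ with $k(b)=k$ that complete them to one of the steps in the sum. We may assume that $S$ is not empty.

Let $I_j$ be the interval with center $c_j(\pi')$ and radius $CRw_j(\pi')$. For $b\in S$ let $I_j(b)$ be the interval with center $c_j(\pi'b)$ and radius $Cw_j(\pi'b)$. We apply the volume preserving map $h^{-1}\pi'_{t_0}$ to \eqref{law}. By \eqref{box}, and since the product of the widths is $1$, we get
\begin{align}\label{e1}
\omega_t(b)\le C\prod_{j=1}^d\frac{|I_j\cap I_j(b)|}{Rw_j(\pi')} .
\end{align}
For $j\in J$ the ratio $|I_j\cap I_j(b)|/D_j(\pi'b)$ is at most $C\min\bigl(1,Re^{-\chi_j(\mu(b))}\bigr)$. Since $H(b)>\lambda(k-1)/2$ it follows that
\begin{align}\label{e2}
\prod_{j\in J}\frac{|I_j\cap I_j(b)|}{D_j(\pi'b)}\le CRe^{-H(b)}\le C_P\,Re^{-\lambda k/2}.
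\end{align}
For $j\notin J$ we have $|y-a_j|\le CD_j(\pi'b)$ on $I_j(b)$, hence
\begin{align}\label{e3}
\frac{|I_j\cap I_j(b)|}{D_j(\pi'b)^{\theta_j}}\le C\int_{I_j\cap I_j(b)}\frac{dy}{|y-a_j|^{\theta_j}} .
\end{align}
Consider a point with coordinates $y_j=a_j$ for $j\in J$ and $y_j\in I_j(b)$ for $j\notin J$. By Lemma \ref{anchor} and \eqref{box} it lies in $h^{-1}(\pi'b)_{t_0}B_{C_P}$. So by (T2) the boxes $\prod_{j\notin J}I_j(b)$, for $b\in S$, overlap at most $C_P$ times. Moreover $\theta_j<1$ for $j\notin J$, so that
\begin{align}\label{e4}
\frac1{Rw_j(\pi')}\int_{I_j}\frac{dy}{|y-a_j|^{\theta_j}}\le C\bigl(Rw_j(\pi')+|c_j(\pi')-a_j|\bigr)^{-\theta_j}\le C\,D_j(\pi')^{-\theta_j}.
\end{align}
Combining \eqref{e1}--\eqref{e4} with the bound on the overlap, we obtain
\begin{align}\label{e5}
\sum_{b\in S}\omega_t(b)\Psi(\pi'b)\le C_P\,R^{1-|J|}e^{-\lambda k/2}\prod_{j\in J}w_j(\pi')^{-1}\prod_{j\notin J}D_j(\pi')^{-\theta_j}.
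\end{align}

Next we compare $\pi'$ with $\pi$. For every $j$, the widths of the partial products from $\pi$ to $\pi'$ are at most $e^{k(\chi_j(\nu)^-+C)}w_j(\pi')$. Each $p_i$ moves $c_j$ by at most $C_P$ times such a width. Hence
\begin{align}
D_j(\pi)\le C_P\,e^{k(\chi_j(\nu)^-+C)}D_j(\pi').
\end{align}
For $j\in J$ we have $D_j(\pi)\le C_Pw_j(\pi)$ by Lemma \ref{anchor}, so the same bound holds with $w_j(\pi')$ in place of $D_j(\pi')$. As $0\le\theta_j\le1$, and $|J|\ge1$ by Lemma \ref{nonempty}, the right side of \eqref{e5} is at most
\begin{align}
C_P\,e^{k(\varphi(\nu)+C-\lambda/2)}\,\Psi(\pi).
\end{align}

Finally we sum over $k$ and $p_1,\dots,p_k$. The map $\ell$ is injective on $P$, so by Lemma \ref{decode} at most $C^k$ words $p_1,\dots,p_k$ occur. Given $b$, each has probability $|P|^{-k}$, which is at most $e^{-k(\varphi(\nu)-\lambda/8)}$ by \eqref{cheapeq}. For $\lambda\ge8C$ the total is therefore at most
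\begin{align}
C_P\,\Psi(\pi)\sum_{k\ge2\log R/\lambda}e^{-k\lambda/4}\le C_P\,R^{-1/2}\,\Psi(\pi).
\end{align}
\end{proof}

\begin{thm}\label{main} Let $\Gamma$ be a crystallographic group of $V$ whose linear part preserves a subspace $W$. Suppose that the linear part has semisimple Zariski closure on $W$ and is virtually solvable on $V/W$. Then $\Gamma$ is virtually polycyclic.
\end{thm}
\begin{proof} We argue by induction on $\dim V$, after the reductions at the beginning of Section 2. If $W=0$, then $\Gamma$ is a solvable discrete linear group, so it is polycyclic \cite{mos}. If $\Gamma_0$ is nontrivial, let $W'$ be given by Lemma \ref{transl}. Then $\Gamma/\Gamma_0$ maps with finite kernel onto a crystallographic group of $V/W'$, which satisfies the hypothesis with the subspace $W/W'$. Since virtually polycyclic groups are closed under extensions, we conclude by induction.

It remains to exclude the case where $W\ne0$ and $\Gamma_0$ is trivial. We have $\Psi(1)\le1$ and $\Psi(g)=e^{\vartheta(\mu(g))}$. Applying Proposition \ref{step} $N$ times gives
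\begin{align}
\Prob(s_1\cdots s_N=g)\le\bigl(C_PR^{-1/2}\bigr)^N e^{-\vartheta(\mu(g))}.
\end{align}
The possible values $g$ lie in $\Gamma(t_0)$, and $|\mu(g)|/N$ is bounded. By (T3) and \eqref{count}, the sum of $e^{-\vartheta(\mu(g))}$ over them is at most $e^{o(N)}$. Hence
\begin{align}
1\le\bigl(C_PR^{-1/2}\bigr)^Ne^{o(N)}.
\end{align}
For $R>C_P^2$ and large $N$ this is a contradiction.
\end{proof}

\section{Examples}
\begin{enumerate}
\item Let $L$ be $\SO(p,q)$ acting on $\R^{p+q}$ with $p+q\ge3$, or the split group $G_2$ acting on $\R^7$. Consider the affine transformations whose linear part has the form
\begin{align}
\begin{pmatrix} l & \ast\\ 0& u\end{pmatrix},
\end{align}
with $l\in L$ and $u$ upper triangular of any size. The unipotent radical of this group of matrices does not commute with $L$, and its nilpotency class is unbounded as the size of $u$ grows. For $L=\SO(2k+2,2k+1)$ the examples of \cite{ams02}, extended by the identity, are free groups of this form that act properly. By Theorem \ref{main}, the blocks $l$ of a crystallographic group of this form are never Zariski dense in $L$.

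\item Let $X$ be a compact complete affine manifold with parallel $1$-forms $\beta_1,\dots,\beta_r$. Suppose that the holonomy on their common kernel has semisimple Zariski closure. The linear part is trivial modulo this kernel, so $\pi_1(X)$ is virtually polycyclic. No rationality of the periods is needed, and the leaves of the foliation $\beta_1=\dots=\beta_r=0$ may be dense in $X$.
\end{enumerate}

\end{document}
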